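\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Lab}{\operatorname{Lab}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ind}{\operatorname{Index}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\| #1 \|}

\begin{document}

\title[K-theory of Iwahori--Hecke algebras]{Topological K-theory of Iwahori--Hecke algebras of arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(W,S)$ be a Coxeter system, $q$ a positive parameter function and $C_r^*(W,q)$ the reduced $C^*$-completion of the Iwahori--Hecke algebra. We prove that $K_*(C_r^*(W,q))$ is canonically independent of $q$, torsion included. This was known for affine Weyl groups, by Solleveld's solution of the Higson--Plymen conjecture, and for right-angled Coxeter groups, by work of Raum and Skalski. We make no assumption on the type of $W$, and we allow twisted crossed products with groups of diagram automorphisms.

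The proof is an index computation on the Coxeter complex. Its analytic input is a Haagerup inequality, which we establish for all Iwahori--Hecke algebras of finite rank. The analogous statement for the universal $C^*$-completions is false.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $(W,S)$ be a Coxeter system with length function $\ell$. A positive parameter function is a map $q : S \to \R_{>0}$ which takes equal values on conjugate generators. Put $\xi_s = q(s)^{1/2} - q(s)^{-1/2}$. The Iwahori--Hecke algebra $\mc H(W,q)$ has a basis $\{N_w : w \in W\}$, with
\begin{equation}\label{eq:mult}
N_s N_w = \begin{cases} N_{sw} & \text{if } \ell(sw) > \ell(w), \\
N_{sw} + \xi_s N_w & \text{if } \ell(sw) < \ell(w). \end{cases}
\end{equation}
Declare the $N_w$ to be orthonormal. Left multiplication then represents $\mc H(W,q)$ by bounded operators on $\ell^2(W)$, and the norm closure of the image is the reduced Hecke $C^*$-algebra $C_r^*(W,q)$. For $q=1$ it is $C_r^*(W)$. When $W$ is affine, these algebras describe tempered representations of reductive $p$-adic groups. For other $W$ they do the same for automorphism groups of buildings, such as complete Kac--Moody groups, and they underlie weighted $L^2$-cohomology \cite{DDJO}.

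The isomorphism class of $C_r^*(W,q)$ can vary with $q$, see \cite{RaSk}. For affine Hecke algebras Higson and Plymen \cite[6.21]{BCH}, and Opdam \cite{Opd} for unequal parameters, conjectured that the K-theory does not. Solleveld proved this in \cite{Sol}. His argument rests on the Plancherel theorem and on elliptic representation theory, and he points out that no proof by noncommutative geometry was available. For later results on Bernstein blocks of $p$-adic groups see \cite{Sol2,ClCr}. Beyond the affine case, Raum and Skalski \cite{RaSk} treated right-angled Coxeter groups, by decomposing $C_r^*(W,q)$ as an iterated amalgamated free product. Neither method applies to, say, the $(2,3,7)$ triangle group. We will prove:

\begin{thmintro}\label{thm:1} \textup{[see Theorem \ref{thm:main}]} \\
Let $(W,S)$ be any Coxeter system with $S$ countable, and let $q$ be any positive parameter function. Deformation of the parameters induces a canonical isomorphism
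\[
K_*(C_r^*(W)) \longrightarrow K_*(C_r^*(W,q)).
\]
The same holds for reduced twisted crossed products with a countable group $\Omega$ acting on $(W,S,q)$, provided that $\Omega$ satisfies the Baum--Connes conjecture with coefficients.
\end{thmintro}

The $C^*$-algebra attached to a root datum in \cite{Sol} is the crossed product of $C_r^*(W^{\mathrm{aff}},q)$ with the abelian group of elements of length zero. So Theorem \ref{thm:1} contains the parameter independence from \cite[Theorem 1]{Sol}, with a proof that needs no classification of representations. It also identifies $K_*(C_r^*(W,q))$ with the $W$-equivariant K-homology of the Davis complex (Corollary \ref{cor:BC}).

To control the $C^*$-norm we need the property of rapid decay.

\begin{thmintro}\label{thm:2} \textup{[see Theorem \ref{thm:RD}]} \\
Suppose that $S$ is finite. There exist constants $C,d$ such that
\[
\Big\| \sum\nolimits_{\ell(w) \leq n} a_w N_w \Big\|_{C_r^*(W,q)} \leq C (1+n)^d \Big( \sum\nolimits_w |a_w|^2 \Big)^{1/2}
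\]
for all $n$ and all $a_w \in \C$.
\end{thmintro}

Such an inequality was known for $q=1$ \cite{Fen}, for affine $W$ \cite{Opd,DeOp} and for right-angled $W$ \cite{CKL}. Our proof uses that the structure constants of $\mc H(W,q)$ have bounded degree in the $\xi_s$. That was conjectured by Lusztig and proven by Chen and Hu \cite{ChHu}. We include a short proof, which follows the walls along a gallery as theirs does. We then count triangles in the spirit of \cite{ChRu}.

The strategy for Theorem \ref{thm:1} comes from the Baum--Connes conjecture. We construct an analogue of the $\gamma$-element of \cite{JuVa,KaSk}, and we trivialize it, following Lafforgue \cite{Laf}, in unconditional Banach completions with small exponential weights. (For right-angled Hecke algebras, unconditional completions also appear in \cite{NPRS}.) Those methods need a group and a space on which it acts. For general $q$ there is no building, and $\mc H(W,q)$ has no comultiplication. As a substitute we use the bimodules $\mc H \otimes_{\mc H_J} \mc H$ for $J \subset S$, which form a Hecke version of the Coxeter complex, compare \cite{Deo,TeWe}. Every operator on the Coxeter complex that moves simplices towards the base chamber lifts to these bimodules. We combine a contraction of this kind with a modification of the boundary map, which cuts the complex along distant walls. It follows that for infinite $W$ all K-theory comes from proper parabolic subalgebras, and we can use induction on $|S|$.

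Theorem \ref{thm:1} fails for the universal $C^*$-completions, already in type $\tilde A_2$ (Proposition \ref{prop:max}). One stronger statement remains open. In the right-angled case $C_r^*(W,q)$ is even KK-equivalent to $C_r^*(W)$ \cite{RaSk}. Our argument passes through Banach algebras, and it does not decide whether this holds for all $W$.

\section{Coxeter groups and Hecke algebras}

Until Paragraph \ref{par:main} we assume that $S$ is finite.

\subsection{Walls} \

In this paragraph we colour the walls of $W$ with finitely many colours, so that walls of the same colour do not cross. This device is well known, see for instance \cite{DrJa}. For the basic facts below we refer to \cite{AB,BB,Hum}.

Let $V$ be the geometric representation of $W$, with simple roots $\alpha_s$, invariant form $(\alpha_s | \alpha_t) = -\cos(\pi/m_{st})$ and root system $\Phi = \Phi^+ \sqcup \Phi^-$. For $\beta \in \Phi$, let $r_\beta$ be the reflection and let $|\beta|$ be the positive root among $\pm\beta$. The set
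\[
\Inv(w) = \{ \beta \in \Phi^+ : w^{-1}\beta \in \Phi^- \}
\]
has $\ell(w)$ elements. The symbol $\leq$ on $W$ always denotes the \emph{weak} order: $u \leq w$ means $\Inv(u) \subset \Inv(w)$, or equivalently $\ell(u) + \ell(u^{-1}w) = \ell(w)$. The formula
\[
w * D = \Inv(w) \,\triangle\, |wD| \qquad (\triangle = \text{symmetric difference})
\]
defines an action of $W$ on the finite subsets of $\Phi^+$, with $w * \Inv(u) = \Inv(wu)$.

For $J \subset S$ let $W_J$ be the standard parabolic subgroup, $\Phi_J$ its root system and
\[
W^J = \{ w \in W : w\alpha_t \in \Phi^+ \text{ for all } t \in J \}.
\]
The shortest element of $wW_J$ is denoted $w^J$. It lies in $W^J$, $w^J \leq w$, and
\begin{equation}\label{eq:invJ}
\Inv(w) \setminus \Inv(w^J) = \{ \beta \in \Inv(w) : w^{-1}\beta \in \Phi_J \}.
\end{equation}
Put $\mc X = \{ (w,J) : J \subset S,\ w \in W^J \}$. Let $\{\omega_t\}$ be the basis of $V^*$ dual to $\{\alpha_t\}$, and let $C_J = \sum_{t \notin J} \R_{>0}\, \omega_t$. The Tits cone $U$ is the disjoint union of the faces $wC_J$ with $(w,J) \in \mc X$. It is convex, its interior contains all chambers, and its interior points have finite stabilizers. For $(w,J) \in \mc X$ and $f \in wC_J$ we have
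\begin{equation}\label{eq:face}
\{ \beta \in \Phi^+ : f(\beta) < 0 \} = \Inv(w).
\end{equation}

We say that distinct $\beta, \beta' \in \Phi^+$ \emph{cross} if all four subsets of $\{\beta,\beta'\}$ occur as $\{\beta,\beta'\} \cap \Inv(w)$. In that case, by convexity, the two walls meet in the interior of $U$. So $r_\beta r_{\beta'}$ is a nontrivial element of finite order.

By Selberg's lemma $W$ has a torsion-free normal subgroup $W_0$ of finite index. The \emph{colour} $c(\beta)$ of a root is the image of $r_\beta$ in $W/W_0$. Then $c(w\beta) = w\, c(\beta) w^{-1}$, and crossing roots have different colours. Let $\nu$ be the number of colours.

\begin{lem}\label{lem:count}
Let $D \subset \Inv(w)$ and $n \geq 0$. Among the sets $D \cap \Inv(u)$ with $u \in W$, at most $(1+n)^\nu$ have cardinality $\leq n$. In particular
\[
\# \{ w' \leq w : \ell(w) - \ell(w') \leq n \} \leq (1+n)^\nu .
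\]
\end{lem}
\begin{proof}
Suppose that $D \cap \Inv(u)$ and $D \cap \Inv(u')$ are different, but contain equally many roots of each colour. Then there are $\beta,\beta' \in D$ of the same colour with $\beta \in \Inv(u) \setminus \Inv(u')$ and $\beta' \in \Inv(u') \setminus \Inv(u)$. The elements $1,u,u',w$ show that $\beta$ and $\beta'$ cross, a contradiction. This proves the first claim. For the second, apply it to $D = \Inv(w^{-1})$ and the elements $u = w^{-1}w' \leq w^{-1}$.
\end{proof}

\subsection{A Haagerup inequality} \

Here we prove Theorem \ref{thm:2}. We attach a label to each corner of a triangle in the Hecke algebra, and we show that a side and its two labels determine each other up to polynomial ambiguity.

The algebra $\mc H(W,q)$ has the involution $N_w^* = N_{w^{-1}}$ and the trace $\tau(\sum a_w N_w) = a_1$. We have $\tau(N_x N_y) = \delta_{xy,1}$, and $\tau$ is faithful on $C_r^*(W,q)$. We write $\norm{a}_2 = \tau(a^* a)^{1/2}$.

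Let $x,y \in W$, fix a reduced expression $x = s_m \cdots s_1$ and put $x_j = s_j \cdots s_1$. A \emph{path} for $(x,y)$ is a sequence $y = z_0, z_1, \ldots, z_m$ such that for each $j$
\begin{itemize}
\item either $z_j = s_j z_{j-1}$,
\item or $z_j = z_{j-1}$ and $\alpha_{s_j} \in \Inv(z_{j-1})$. Then we call $j$ a \emph{fold}.
\end{itemize}
By \eqref{eq:mult}
\begin{equation}\label{eq:paths}
N_x N_y = \sum\nolimits_{\text{paths}} \Big( \prod\nolimits_{\text{folds } j} \xi_{s_j} \Big) N_{z_m} .
\end{equation}
The existence of a bound in the next lemma is the main result of \cite{ChHu}.

\begin{lem}\label{lem:folds}
A path has at most $\nu$ folds.
\end{lem}
\begin{proof}
Put $P_j = \Inv(x_j) \cap \Inv(z_j)$. We show that the number of colours in $P_j$ never decreases, and that it increases at every fold. Abbreviate $s = s_j$, $x' = x_{j-1}$, $z' = z_{j-1}$ and $P = P_{j-1}$. Note that $\alpha_s \notin \Inv(x')$. A positive root $\beta \neq \alpha_s$ lies in $\Inv(su)$ if and only if $s\beta \in \Inv(u)$. So if $j$ is not a fold, then $P_j \supset sP$, and we are done.

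Let $j$ be a fold. Then $P_j = \Inv(sx') \cap \Inv(z')$, and for $\beta \in P$:
\[
\beta \in P_j \Longleftrightarrow s\beta \in \Inv(x'), \qquad s\beta \in P_j \Longleftrightarrow s\beta \in \Inv(z').
\]
Write $s\beta = \beta + k\alpha_s$. If $k \leq 0$ then $s\beta \in \Inv(x')$, and if $k \geq 0$ then $s\beta \in \Inv(z')$. Hence $P_j$ contains at least one of $\beta$ and $s\beta$.

Conjugation by $s$ divides the colours into orbits of size 1 or 2. We just saw that $c(P_j)$ meets every orbit that $c(P)$ meets. Suppose that $\{c(\beta), c(\beta')\}$ is an orbit of size 2, with $\beta,\beta' \in P$. If $P_j$ contains $\{\beta,\beta'\}$ or $\{s\beta,s\beta'\}$, then $c(P_j)$ contains this orbit. Otherwise, possibly after exchanging $\beta$ and $\beta'$, we have $s\beta \notin P_j$ and $\beta' \notin P_j$, so $s\beta' \in P_j$. The inversion sets of $1, x', sz', z'$ then meet $\{\beta, s\beta'\}$ in $\emptyset, \{\beta\}, \{s\beta'\}, \{\beta,s\beta'\}$, respectively. That is impossible, because $c(\beta) = c(s\beta')$.

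So $c(P_j)$ meets every orbit in at least as many colours as $c(P)$. Finally, the elements $1,s,x',z'$ show that $\alpha_s$ crosses every $\beta \in P$. As $\alpha_s \in P_j$, the orbit $\{c(\alpha_s)\}$ lies in $c(P_j)$ and not in $c(P)$.
\end{proof}

Call $(x,y,z)$ a \emph{triangle} if $\tau(N_x N_y N_z) \neq 0$. This condition is invariant under cyclic permutations, and it implies that some path for $(x,y)$ ends at $z^{-1}$. Put
\[
\Lab(x,y) = \Inv(x^{-1}) \cap \Inv(y).
\]
A pair $(D',D)$ of finite subsets of $\Phi^+$ is called a \emph{labelling} of $x$ if $D' = \Lab(z,x)$ and $D = \Lab(x,y)$ for some triangle $(x,y,z)$.

\begin{lem}\label{lem:labels}
An element of length $\leq n$ has at most $(1+n)^{2\nu}$ labellings. Conversely, a given pair $(D',D)$ is a labelling of at most $[W:W_0](1+n)^{\nu(2\nu+1)}$ elements of length $\leq n$.
\end{lem}
\begin{proof}
The first statement follows from Lemma \ref{lem:count}. For the second, take a triangle $(x,y,z)$ with these labels and with $\ell(x) = m \leq n$, and a path from $y$ to $z^{-1}$. Put
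\[
o_j = x_j^{-1} z_j, \qquad D_j = \Inv(x^{-1}) \cap \Inv(o_j).
\]
Then $D_0 = D$, and $D_j = D_{j-1}$ unless $j$ is a fold. At a fold, the root $\gamma = x_{j-1}^{-1}\alpha_{s_j}$ lies in $D_{j-1}$, and $o_j = r_\gamma o_{j-1}$. We claim that
\begin{equation}\label{eq:Dj}
D_j \subset D_{j-1} \cup r_\gamma D_{j-1}.
\end{equation}
Let $\beta \in D_j \setminus D_{j-1}$ and write $r_\gamma \beta = \beta + k\gamma$. The element $o_{j-1}^{-1}$ sends $\beta$ to $\Phi^+$, and it sends $\gamma$ and $r_\gamma\beta$ to $\Phi^-$. So $k > 0$. Then $r_\gamma \beta$ is a positive combination of elements of $\Inv(x^{-1})$, and therefore it lies in $\Inv(x^{-1})$. Thus $r_\gamma\beta \in D_{j-1}$, proving \eqref{eq:Dj}. Moreover
\begin{align*}
D_j \cap D_{j-1} & = D_{j-1} \cap \Inv(o_j), \\
D_j \cap r_\gamma D_{j-1} & = r_\gamma \big( (D_{j-1} \cap \Inv(r_\gamma x^{-1})) \setminus \Inv(r_\gamma) \big).
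\end{align*}
If we know $D_{j-1}$, but not $x$, there are at most $n$ choices for $\gamma$. By Lemma \ref{lem:count} that leaves at most $n(1+n)^{2\nu}$ possibilities for $D_j$. By Lemma \ref{lem:folds}, $D$ determines $D_m$ up to $(1+n)^{\nu(2\nu+1)}$ possibilities.

The map $\beta \mapsto -x\beta$ is a bijection $\Inv(x^{-1}) \to \Inv(x)$. Since $o_m = x^{-1}z^{-1}$, it sends $D_m$ onto $\Inv(x) \setminus \Inv(z^{-1})$. Hence $x * D_m = D'$. So $D_m$ and $D'$ determine $x$ up to the stabilizer of $D_m$. That group consists of elements of length $\leq 2|D_m|$, so it is finite and embeds in $W/W_0$.
\end{proof}

\begin{thm}\label{thm:RD}
There exist $C,d$ such that $\norm{a} \leq C(1+n)^d \norm{a}_2$ for every $n$ and every $a \in \mc H(W,q)$ supported on elements of length $\leq n$.
\end{thm}
\begin{proof}
Let $a,b,c$ be supported in length $\leq n$. Let $X_a$ be the matrix whose entry at $(D',D)$ is the sum of the $|a_x|$ over all $x$ with labelling $(D',D)$. By Lemma \ref{lem:labels} and the Cauchy--Schwarz inequality, its Hilbert--Schmidt norm is at most $\norm{a}_2$ times a fixed polynomial in $n$. Put $\kappa = \max_s |\xi_s|$. By \eqref{eq:paths} and Lemma \ref{lem:folds}, $|\tau(N_x N_y N_z)| \leq (1+\kappa n)^\nu$ when $\ell(x) \leq n$. Therefore
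\[
|\tau(abc)| \leq (1+\kappa n)^\nu \sum\nolimits_{\text{triangles}} |a_x b_y c_z| \leq (1+\kappa n)^\nu \operatorname{tr}(X_a X_b X_c).
\]
The trace is bounded by the product of the three Hilbert--Schmidt norms. Replacing $n$ by $2n$ and taking $c = (ab)^*$, we find $C_1,d$ such that
\begin{equation}\label{eq:bilinear}
\norm{ab}_2 \leq C_1 (1+n)^d \norm{a}_2 \norm{b}_2 .
\end{equation}
It suffices to prove the theorem for self-adjoint $a$. Since $\tau$ is faithful, $\norm{a} = \lim_j \norm{a^{2^j}}_2^{2^{-j}}$. Applying \eqref{eq:bilinear} to the successive squares of $a$, we get
\[
\norm{a} \leq \norm{a}_2 \prod\nolimits_{j \geq 1} \big( C_1 2^{jd} (1+n)^d \big)^{2^{-j}} = 4^d C_1 (1+n)^d \norm{a}_2 . \qedhere
\]
\end{proof}

\subsection{The Coxeter complex} \

The Coxeter complex of an infinite Coxeter group is contractible. We need a contraction that respects the weak order and has polynomial growth.

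Order $S$, and let $\Lambda$ be the exterior algebra of $\C^S$, with orthonormal basis $\{e_J : J \subset S\}$. Let $\epsilon_t$ be exterior multiplication by $e_t$, and let $\iota_t$ be its adjoint. We write the basis vectors of $\C\mc X$ as $[w,J]$ or as $[w,e_J]$, the latter notation being linear in the second variable. The degree of $[w,J]$ is $|J|$. Put
\[
\partial = \sum\nolimits_{t \in S} \partial^t, \qquad \partial^t [w,e_J] = [w^{J \cup \{t\}}, \epsilon_t e_J].
\]
Up to signs which depend only on $J$, $(\C\mc X,\partial)$ is the augmented chain complex of the Coxeter complex. Here $(w,J)$ is the simplex with vertices $w\omega_t$ for $t \notin J$, and $(1,S)$ is the empty simplex.

We call a complex $\mc X \times \mc X$ matrix $m$ \emph{triangular} if $m_{(w',J'),(w,J)} = 0$ unless $w' \leq w$. These matrices form an algebra, which contains $\partial$. For $\sigma > 0$ we put
\[
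\norm{m}_{(\sigma)} = \sup_{(w,J)} \sum_{(w',J')} |m_{(w',J'),(w,J)}| \, e^{-\sigma(\ell(w) - \ell(w'))}.
\]

\begin{prop}\label{prop:contraction}
Let $W$ be infinite. There exists a triangular matrix $h$ of degree $-1$ such that $\partial h + h \partial = 1$ and $\norm{h}_{(\sigma)} < \infty$ for all $\sigma > 0$.
\end{prop}
\begin{proof}
Put $\rho = \sum_t \omega_t$. Since $\Phi^+$ is infinite, \eqref{eq:face} shows that $-\rho \notin U$. For a simplex $\mf s = (w,J)$, let $\rho \star \mf s$ be the affine singular simplex in $V^*$ with vertices $\rho$ and $w\omega_t$, $t \notin J$. Its image lies in $U \setminus \{0\}$. All its points are nonnegative on $\Phi^+ \setminus \Inv(w)$. So by \eqref{eq:face} it meets only faces $w''C_{J''}$ with $w'' \leq w$.

We turn it into a simplicial chain with Whitney forms \cite[IV.27]{Whi}. Regard the barycentric coordinates $b_v$ of the Coxeter complex as functions on $U \setminus \{0\}$, homogeneous of degree 0. On each closed face they are quotients of linear functions. For an oriented simplex $\mf s'$ with vertices $v_0,\ldots,v_k$, put
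\[
\eta_{\mf s'} = k! \sum\nolimits_i (-1)^i b_{v_i} \, db_{v_0} \wedge \cdots \wedge \widehat{db_{v_i}} \wedge \cdots \wedge db_{v_k}.
\]
These forms are compatible with restriction to faces, and $\eta_{\mf s'}$ vanishes on the closed faces that do not contain $\mf s'$. The integral of $\eta_{\mf s'}$ over a $k$-simplex $\mf s$ is $\delta_{\mf s,\mf s'}$. The map $\mf s' \mapsto \eta_{\mf s'}$ intertwines the simplicial coboundary with the exterior derivative, and $\sum_v \eta_v = 1$.

Let $\theta$ be an affine singular $k$-simplex in $U \setminus \{0\}$ that meets only finitely many faces. The faces cut its domain into finitely many convex pieces. By Stokes' theorem on those pieces,
\[
I(\theta) = \sum\nolimits_{\dim \mf s' = k} \Big( \int \theta^* \eta_{\mf s'} \Big) \mf s'
\]
defines a map of augmented chain complexes. It is the identity on the simplices of the Coxeter complex. Hence $h(\mf s) = I(\rho \star \mf s)$ satisfies $\partial h + h\partial = 1$.

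Consider the coefficient of $\mf s' = (w',J')$ in $h(\mf s)$. On one convex piece, any $k$ of the functions $b_v \circ \theta$ define a projective map to $[0,1]^k$. Such a map is injective, or its Jacobian vanishes identically. So one piece contributes at most $(k+1)! \leq |S|!$. A piece contributes only if it lies in a face $(w'',J'')$ whose closure contains $\mf s'$, and then $w' \leq w'' \leq w$. Thus $h$ is triangular and, by Lemma \ref{lem:count}, the coefficient is at most
\[
|S|! \, 2^{|S|} (1 + \ell(w) - \ell(w'))^\nu
\]
in absolute value. A second application of Lemma \ref{lem:count} gives $\norm{h}_{(\sigma)} < \infty$.
\end{proof}

\subsection{Distant walls} \
\label{par:depth}

We now construct a second pair of operators on $\C\mc X$, out of the distances from the base chamber to the walls of $w$. Then we relate this pair to $\partial$.

For $\beta \in \Phi^+$ let $\dep(\beta)$ be the minimal length of a $g \in W$ such that $g\beta$ is simple. Up to a shift by 1, this is the depth from \cite{BrHo}. For $\beta \in \Phi^-$ we put $\dep(\beta) = 0$. Then $|\dep(s\beta) - \dep(\beta)| \leq 1$ for all $\beta \in \Phi$ and $s \in S$. Let $O = [0,\infty)^S$, and define $v : W \to O$ by $v_t(w) = \dep(w\alpha_t)$. We note that
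\begin{equation}\label{eq:v}
\begin{aligned}
& |v_t(gw) - v_t(w)| \leq \ell(g), \\
& v_t(w) = 0 \quad \text{if } w\alpha_t \in \Phi^- \text{ or } wtw^{-1} \in S.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:proper}
The preimage under $v$ of a bounded set is finite.
\end{lem}
\begin{proof}
We may assume that $W$ is irreducible and infinite. The smallest eigenvalue of the Gram matrix $(\alpha_s | \alpha_t)$ is then $\leq 0$, and by Perron--Frobenius it has a positive eigenvector. This gives $\delta = \sum_t c_t \alpha_t$ with all $c_t > 0$ and $(\delta | \alpha_s) \leq 0$ for all $s$. By induction on $\ell(w)$, $w\delta - \delta$ is a nonnegative combination of positive roots. With $\rho = \sum_t \omega_t$ we get $\sum_t c_t \, \rho(w\alpha_t) > 0$.

If $v(w)$ is bounded, then the positive roots among the $w\alpha_t$ lie in a finite set. The inequality bounds the negative ones as well. So $w$ lies in a bounded set of matrices. Now use that $W$ is discrete in $GL(V)$ \cite[\S 6.2]{Hum}.
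\end{proof}

Let $\overline Q$ be the $C^*$-algebra of functions $f : O \to \operatorname{End}(\Lambda)$ which extend continuously to the radial compactification of $O$ and satisfy
\begin{equation}\label{eq:Q}
f(x)_{J',J} = 0 \quad \text{whenever } x_t = 0 \text{ for some } t \in J \triangle J'.
\end{equation}
Let $Q$ be the ideal of those that vanish at infinity. Both algebras are subhomogeneous, hence nuclear. For $\lambda \geq 1$ we put
\[
\Op_\lambda(f) [w,J] = \sum\nolimits_{J'} f(v(w)/\lambda)_{J',J} \, [w,J'], \qquad \Op = \Op_1 .
\]
By \eqref{eq:v} and \eqref{eq:Q}, only $J'$ with $w \in W^{J'}$ occur. So $\Op_\lambda$ is a $*$-representation of $\overline Q$ on $\ell^2(\mc X)$, by triangular matrices. The functions
\[
f^+(x) = \frac{1 + |x|_1}{1 + |x|_2^2} \sum\nolimits_t x_t \epsilon_t, \qquad f^-(x) = \frac{1}{1 + |x|_1} \sum\nolimits_t x_t \iota_t, \qquad F = f^+ + f^-
\]
lie in $\overline Q$. They satisfy
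\begin{equation}\label{eq:F}
(f^\pm)^2 = 0, \qquad F^2 = f^+ f^- + f^- f^+ = |x|_2^2 / (1 + |x|_2^2) \in 1 + Q.
\end{equation}

For $k \geq 1$, $\beta \in \Phi^+$ and $w' \leq w$ we put
\[
\mu_k(\beta) = \max(0, 1 - \dep(\beta)/k), \qquad \mu_k(w',w) = \prod\nolimits_{\beta \in \Inv(w) \setminus \Inv(w')} \mu_k(\beta).
\]
Multiplying the entry at $((w',J'),(w,J))$ by $\mu_k(w',w)$ defines a unital endomorphism $m \mapsto m_k$ of the algebra of triangular matrices. It does not increase $\norm{\cdot}_{(\sigma)}$. In particular, for infinite $W$,
\begin{equation}\label{eq:dk}
\partial_k^2 = 0, \qquad \partial_k h_k + h_k \partial_k = 1,
\end{equation}
and the norms of $\partial_k$ and $h_k$ are bounded independently of $k$.

We say that a matrix \emph{vanishes at infinity} if the $\ell^1$-norm of its column $(w,J)$ tends to 0 as $\ell(w) \to \infty$.

\begin{lem}\label{lem:parametrix}
For every $k$, the matrix $\partial_k \Op(f^-) + \Op(f^-) \partial_k - 1$ vanishes at infinity.
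\end{lem}
\begin{proof}
If $w' \leq w$, then $ww'^{-1}$ is the product, in some order, of the $r_\beta$ with $\beta \in \Inv(w) \setminus \Inv(w')$. The support of $\mu_k$ is finite. So by \eqref{eq:v} there is a constant $C$, depending on $k$, such that
\begin{equation}\label{eq:close}
\mu_k(w',w) \neq 0 \quad \Longrightarrow \quad |v_t(w') - v_t(w)| \leq C \text{ for all } t.
\end{equation}
Write $\Op(f^-) = \sum_t \iota_t \chi_t$, where $\iota_t [w,e_J] = [w,\iota_t e_J]$ and $\chi_t$ is the diagonal matrix with entries $v_t(w)/(1 + |v(w)|_1)$. By \eqref{eq:close} and Lemma \ref{lem:proper}, the matrices $[\chi_t,\partial_k]$ and $1 - \sum_t \chi_t$ vanish at infinity. So it suffices to treat $(\partial_k \iota_t + \iota_t \partial_k - 1)\chi_t$. On the set of $w$ with $v_t(w) \leq C$, $\chi_t$ tends to 0. It remains to show that
\begin{equation}\label{eq:homotopy}
(\partial_k \iota_t + \iota_t \partial_k)[w,J] = [w,J] \qquad \text{if } v_t(w) > C.
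\end{equation}
In that situation $w\alpha_t \in \Phi^+$, so the summand $\partial_k^t$ of $\partial_k$ contributes exactly $[w,J]$. A summand $\partial_k^r$ with $r \neq t$ contributes nothing unless $t \in J$ and $r \notin J$. In that case put $L = J \cup \{r\}$ and $L' = L \setminus \{t\}$. The contribution is
\[
\mu_k(w^{L'},w) \, [w^{L'}, \epsilon_r \iota_t e_J] + \mu_k(w^L,w) \, [w^L, \iota_t \epsilon_r e_J].
\]
We have $w^L \leq w^{L'} \leq w$. If $\mu_k(w^{L'},w) = 0$, both terms are zero. Otherwise $v_t(w^{L'}) > 0$ by \eqref{eq:close}. Then $w^{L'} \in W^L$, so $w^{L'} = w^L$ and the two terms cancel. This proves \eqref{eq:homotopy}.
\end{proof}

\section{Topological K-theory}

\subsection{Families of Hecke $C^*$-algebras} \
\label{par:families}

In this paragraph we let the parameters vary, and we transfer the operators from Paragraph \ref{par:depth} to a bimodule over the Hecke algebra.

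Let $Z$ be a compact metrizable space, and let $z \mapsto q_z$ be a continuous family of positive parameter functions. Let $\Gamma$ be a finite group that acts on $(W,S)$, not necessarily faithfully, and fixes every $q_z$. Let $\mc H$ be the Hecke algebra over $C(Z)$, defined by \eqref{eq:mult} with $\xi_s \in C(Z)$. The operators $N_w$ depend norm continuously on $z$, and the closure of $\mc H$ in $C(Z,B(\ell^2(W)))$ is
\[
A = A(Z) = \{ a \in C(Z, B(\ell^2(W))) : a(z) \in C_r^*(W,q_z) \text{ for all } z \}.
\]
For $J \subset S$ we have the analogous algebras $\mc H_J$ and $A_J$ for $(W_J,J)$. As an $\mc H(W_J,q_z)$-module, $\ell^2(W)$ is a multiple of $\ell^2(W_J)$. So $A_J$ is a $C^*$-subalgebra of $A$.

We recall two K-theoretic notions, see \cite{Bla,GHT}. For a $\Gamma$-$C^*$-algebra $D$ we write
\[
K_*^\Gamma(D) = K_*(D \rtimes \Gamma), \qquad D_\infty = C_b([1,\infty),D) / C_0([1,\infty),D).
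\]
An equivariant \emph{asymptotic morphism} $\phi$ from $D'$ to $D$ is an equivariant $*$-homo\-mor\-phism $D' \to D_\infty$. Since $C_0([1,\infty),D)$ is contractible, it induces
\[
\phi_* : K_*^\Gamma(D') \to K_*^\Gamma(D_\infty) \cong K_*^\Gamma(C_b([1,\infty),D)) \to K_*^\Gamma(D),
\]
the last map being evaluation at 1. These maps commute with the Bott isomorphisms $K_*^\Gamma(D) \cong K_*^\Gamma(C_0(\C^S) \otimes D)$.

Next, let $\mc B$ be a unital Banach algebra with a closed ideal $\mc K$ and a grading element of square 1. Let $P$ be an even idempotent, and let $T \in P\mc BP$ be odd and invertible modulo $P\mc KP$. The component of $T$ from the even to the odd part of $P$ defines a class $\Ind(T) \in K_0(\mc B,\mc B/\mc K) \cong K_0(\mc K)$. The index is natural and constant along norm continuous paths. It is zero if $T$ is invertible in $P\mc BP$.

Consider the $\mc H$-bimodule
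\[
M = \bigoplus\nolimits_{J \subset S} (\mc H \otimes_{\mc H_J} \mc H) \otimes e_J .
\]
As a right module it is free on the elements $[w,J] = (N_w \otimes 1) \otimes e_J$ with $(w,J) \in \mc X$. If $w \in W^J$ and $s \in S$, then either $sw \in W^J$ or $sw = wt$ with $t \in J$. The left action $\pi$ is given by
\begin{equation}\label{eq:pi}
\pi(N_s)[w,J] = \begin{cases} [sw,J] & \text{if } sw \in W^J,\ \ell(sw) > \ell(w), \\
[sw,J] + [w,J]\xi_s & \text{if } sw \in W^J,\ \ell(sw) < \ell(w), \\
[w,J] N_t & \text{if } sw = wt,\ t \in J. \end{cases}
\end{equation}
The unitary $\ell^2(W^J) \otimes \ell^2(W_J) \to \ell^2(W)$, $N_w \otimes N_u \mapsto N_{wu}$, identifies this with the regular representation. Hence $\pi$ extends to a $*$-representation of $A$ on the Hilbert $A_J$-module $\ell^2(W^J) \otimes A_J$. Inducing these to $A$, we obtain a representation $\pi$ of $A$ on $\mc E = \ell^2(\mc X) \otimes A$.

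The group $\Gamma$ acts on $O$ and on $\Lambda$, hence on $\overline Q$, $M$ and $\mc E$. The maps $\pi$ and $\Op_\lambda$ are equivariant, and $f^\pm$ are invariant. The crossed products $M \rtimes \Gamma$ and $\mc E \rtimes \Gamma$ still have the basis $\mc X$, now over $\mc H \rtimes \Gamma$ and $A \rtimes \Gamma$. On them $\pi(\gamma)[w,e_J] = [\gamma(w),\gamma e_J]\gamma$ for $\gamma \in \Gamma$.

\begin{lem}\label{lem:comm}
Let $f \in \overline Q$. The commutator $[\Op_\lambda(f),\pi(N_s)]$ sends $[w,J]$ to
\[
\sum\nolimits_{J'} \big( f(v(sw)/\lambda) - f(v(w)/\lambda) \big)_{J',J} \, [sw,J']
\]
if $sw \in W^J$, and to $0$ otherwise. For every $a \in A$, the operator $[\Op_\lambda(f),\pi(a)]$ on $\mc E$ is compact, and its norm tends to $0$ as $\lambda \to \infty$. If $f \in Q$, then $\Op_\lambda(f)$ is compact.
\end{lem}
\begin{proof}
If $sw = wt$ with $t \in S$, then $v_t(w) = 0$. By \eqref{eq:Q}, any $[w,J']$ occurring in $\Op_\lambda(f)[w,J]$ then has $t \in J'$ if and only if $t \in J$. So all these $[w,J']$ fall under the same case of \eqref{eq:pi} as $[w,J]$, and the formula follows. By \eqref{eq:v} and uniform continuity, its coefficients tend to 0 uniformly as $\lambda \to \infty$. For fixed $\lambda$ they tend to 0 as $\ell(w) \to \infty$, by Lemma \ref{lem:proper} and continuity on the radial compactification. The $N_s$ and $C(Z)$ generate $A$, which gives the second claim. The last one follows from Lemma \ref{lem:proper}.
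\end{proof}

Thus $a \otimes f \mapsto (\pi(a)\Op_\lambda(f))_{\lambda \geq 1}$ defines an equivariant asymptotic morphism $\phi$ from $A \otimes Q$ to $\mc K(\mc E)$. By Morita invariance it induces
\[
\phi_* : K_0^\Gamma(A \otimes Q) \to K_0^\Gamma(A).
\]
Let $p \in M_n(A \rtimes \Gamma)$ be a projection. Viewed in $M_n((A \otimes \overline Q) \rtimes \Gamma)$, it commutes with $F$ and with the grading $(-1)^{|J|}$. By \eqref{eq:F}, $pF$ has an index $y(p) \in K_0^\Gamma(A \otimes Q)$. By Lemma \ref{lem:comm}, the family $\pi(p)\Op_\lambda(F)\pi(p)$ has an index in $K_0(C_b([1,\infty), \mc K(\mc E \rtimes \Gamma)))$. By naturality this index lifts the image of $y(p)$. Therefore
\begin{equation}\label{eq:index}
\phi_*(y(p)) = \Ind \big( \pi(p) \Op(F) \pi(p) \big) \in K_0(A \rtimes \Gamma).
\end{equation}

\subsection{A vanishing theorem} \

We will show that \eqref{eq:index} is zero when $W$ is infinite. The boundary map need not be bounded on $\mc E$, so we pass to Banach completions, as in \cite{Laf}.

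Fix $\kappa \geq \max_{s,z} |\xi_s(z)|$. Let $\mc H^+$ be the crossed product of $\Gamma$ with the complex Hecke algebra in which all $\xi_s$ equal $\kappa$. It has the basis $N_g$, $g \in W \rtimes \Gamma$, and we put $\ell(w\gamma) = \ell(w)$. Write $\preceq$ for coefficientwise inequality in $\mc H^+$ and $\norm{\cdot}_+$ for the operator norm on $\ell^2(W \rtimes \Gamma)$. By \eqref{eq:paths} the structure constants of $\mc H^+$ are nonnegative, and they dominate those of $\mc H \rtimes \Gamma$ in absolute value. In particular $0 \preceq a \preceq b$ implies $\norm{a}_+ \leq \norm{b}_+$.

For $a = \sum_g a_g N_g \in \mc H \rtimes \Gamma$, $z \in Z$ and $\sigma \geq 0$ we put
\[
|a|_z = \sum\nolimits_g |a_g(z)| N_g \in \mc H^+, \qquad
\norm{a}_\sigma = \sup_z \Big\| \sum\nolimits_g e^{\sigma\ell(g)} |a_g(z)| N_g \Big\|_+ .
\]
Then $|ab|_z \preceq |a|_z |b|_z$, and $\norm{\cdot}_\sigma$ is an algebra norm. Let $\mc A_\sigma$ be the completion. There are contractive homomorphisms $\mc A_\sigma \to \mc A_0 \to A \rtimes \Gamma$.

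\begin{lem}\label{lem:spectral}
Every projection in $M_n(A \rtimes \Gamma)$ is equivalent to a projection which is the image of an idempotent in $M_n(\mc A_\sigma)$, for some $\sigma > 0$.
\end{lem}
\begin{proof}
Approximate the projection by a self-adjoint $a \in M_n(\mc H \rtimes \Gamma)$, so closely that $b = a^2 - a$ has $C^*$-norm $\norm{b} < 1/4$. Suppose that $b$ is supported in length $\leq m$. The $\ell^2$-norm of the coefficients is at most the $C^*$-norm, so Theorem \ref{thm:RD} for the parameter $\kappa$ gives
\[
\norm{b^j}_\sigma \leq C e^{\sigma m j} (1 + mj)^d \norm{b}^j \qquad \text{for all } j.
\]
For small $\sigma > 0$, the spectral radius of $b$ in $M_n(\mc A_\sigma)$ is therefore less than $1/4$. Then the spectrum of $a$ in $M_n(\mc A_\sigma)$ avoids the line with real part $1/2$, and holomorphic functional calculus provides the idempotent.
\end{proof}

Fix $\sigma > 0$. For $y = \sum [w,J] \, y_{w,J} \in M \rtimes \Gamma$ we put
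\[
\Theta_z(y) = \sum\nolimits_{(w,J)} e^{\sigma\ell(w)} N_w \, |y_{w,J}|_z \in \mc H^+, \qquad \norm{y} = \sup_z \norm{\Theta_z(y)}_+ .
\]
The completion $E$ is a right Banach $\mc A_0$-module. We will use three kinds of operators on it.
\begin{enumerate}[(i)]
\item In each case of \eqref{eq:pi} we have $\Theta_z(\pi(N_s)y) \preceq e^\sigma N_s \Theta_z(y)$. In the third case this uses $N_w N_t = N_s N_w$. Also $\Theta_z(\pi(\gamma)y) = N_\gamma \Theta_z(y)$. Hence $\pi$ extends to a contractive representation of $\mc A_\sigma$ on $E$.
\item For a triangular matrix $m$ we define a map of right modules by
\[
\widehat m \, [w,J] = \sum\nolimits_{(w',J')} m_{(w',J'),(w,J)} \, [w',J'] \, N_{w'^{-1}w}.
\]
Since $N_{w'} N_{w'^{-1}w} = N_w$ for $w' \leq w$, the map $m \mapsto \widehat m$ is a homomorphism, and $\Theta_z(\widehat m y) \preceq \norm{m}_{(\sigma)} \Theta_z(y)$. So $\norm{\widehat m} \leq \norm{m}_{(\sigma)}$. For $m = \Op(f)$ we simply have $\widehat m = m$.
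\item Let $T$ be a scalar matrix that sends each $[w,J]$ into the span of the $[sw,J']$, with columns of $\ell^1$-norm $\leq c$. Since $N_{sw} \preceq N_s N_w$, we have $\norm{T} \leq c \, e^\sigma \norm{N_s}_+$.
\end{enumerate}

The coordinate projections of $E$ are contractive. Each $N_w$ is invertible in $\mc H^+$, so any $n$ basis vectors generate a submodule isomorphic to $\mc A_0^n$. Let $\mc K_\sigma$ be the closure, in the operator norm, of the finite $\mc X \times \mc X$ matrices over $\mc A_0$. It is the closure of an increasing union of subalgebras isomorphic to $M_n(\mc A_0)$, so
\begin{equation}\label{eq:KK}
K_0(\mc K_\sigma) \cong K_0(\mc A_0).
\end{equation}
Let $\mc B_\sigma$ be the Banach algebra of bounded module maps $T$ of $E$ with $T\mc K_\sigma + \mc K_\sigma T \subset \mc K_\sigma$. It contains every bounded matrix with finite rows and columns, so it contains $\pi(\mc A_\sigma)$ and $\Op(\overline Q)$. It also contains $\widehat m$ whenever $\norm{m}_{(\sigma/2)} < \infty$. Indeed, the columns of $m$ are finite, and every row can be approximated in $\norm{\cdot}_{(\sigma)}$ by its finite truncations.

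Operators of type (ii) or (iii) whose scalar matrix vanishes at infinity lie in $\mc K_\sigma$, as one sees by truncation. So Lemmas \ref{lem:proper}, \ref{lem:parametrix} and \ref{lem:comm} imply that
\begin{equation}\label{eq:compact}
\Op(F)^2 - 1, \quad [\Op(f^\pm),\pi(a)], \quad \widehat{\partial_k} \Op(f^-) + \Op(f^-) \widehat{\partial_k} - 1 \quad \text{lie in } \mc K_\sigma,
\end{equation}
for all $a \in \mc A_\sigma$ and all $k$.

\begin{lem}\label{lem:almost}
For every $a \in \mc A_\sigma$, $\lim_{k \to \infty} \norm{[\widehat{\partial_k},\pi(a)]} = 0$.
\end{lem}
\begin{proof}
The $\widehat{\partial_k}$ are uniformly bounded and commute with $C(Z)$ and $\Gamma$. So we may take $a = N_s$. On the summand of $M$ indexed by $J$ with $t \notin J$, the operator $\widehat{\partial^t}$ is up to sign the quotient map $\mc H \otimes_{\mc H_J} \mc H \to \mc H \otimes_{\mc H_L} \mc H$, where $L = J \cup \{t\}$. It commutes with $\pi(N_s)$. Further, $\partial_k^t$ is $\partial^t$ composed with the diagonal matrix with entries $\mu_k(w^L,w)$. By \eqref{eq:pi}, the commutator $[\widehat{\partial_k^t},\pi(N_s)]$ sends $[w,J]$ to
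\[
\big( \mu_k((sw)^L,sw) - \mu_k(w^L,w) \big) \, \widehat{\partial^t} \, [sw,J]
\]
if $sw \in W^J$, and to 0 otherwise.

By \eqref{eq:invJ}, $s$ maps $\Inv(w) \setminus \Inv(w^L)$ onto $\Inv(sw) \setminus \Inv((sw)^L)$, if we discard $\alpha_s$ from both sets. We have $\mu_k(\alpha_s) = 1$, and $|\mu_k(s\beta) - \mu_k(\beta)| \leq 1/k$ for the other positive roots. So the above difference is at most $j/k$ in absolute value, where $j = \ell(sw) - \ell((sw)^L)$. The term $[w,J]y_{w,J}$ of $y$ therefore contributes at most
\[
\frac{j}{k} \, e^{\sigma(\ell(sw) - j)} N_{sw} |y_{w,J}|_z \preceq \frac{e^\sigma}{\sigma k} \, N_s \, e^{\sigma\ell(w)} N_w |y_{w,J}|_z
\]
to $\Theta_z$ of the image. Hence $\norm{[\widehat{\partial_k^t},\pi(N_s)]} \leq e^\sigma \norm{N_s}_+ / (\sigma k)$.
\end{proof}

\begin{thm}\label{thm:vanishing}
If $W$ is infinite, then $\phi_*(y(p)) = 0$ for every projection $p \in M_n(A \rtimes \Gamma)$.
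\end{thm}
\begin{proof}
By Lemma \ref{lem:spectral} we may assume that $p$ comes from an idempotent in $M_n(\mc A_\sigma)$. Let $P \in M_n(\mc B_\sigma)$ be the image of that idempotent under $\pi$. It has degree 0 for the grading by $|J|$. We first show that
\begin{equation}\label{eq:zero}
\Ind(P \Op(F) P) = 0 \quad \text{in } K_0(\mc K_\sigma).
\end{equation}
For $\theta \in [0,1]$ we put
\[
D = \widehat{\partial_k}, \qquad H_\theta = (1-\theta) \widehat{h_k} + \theta \Op(f^-), \qquad T_\theta = P(D + H_\theta)P.
\]
The norms of $D$ and $H_\theta$ are bounded independently of $k$ and $\theta$. By $D^2 = 0$ and Lemma \ref{lem:almost},
\[
T_\theta^2 = P(DH_\theta + H_\theta D)P + (PH_\theta P)^2 + R,
\]
where $\norm{R} \to 0$ as $k \to \infty$, uniformly in $\theta$. By \eqref{eq:dk} and \eqref{eq:compact}, the first term equals $P$ modulo $M_n(\mc K_\sigma)$. For $\theta = 0$ it equals $P$ exactly. The second term has degree $-2$, so its $(|S|+1)$-th power is zero. Hence $P + (PH_\theta P)^2$ has an inverse in $PM_n(\mc B_\sigma)P$, with norm bounded independently of $k$ and $\theta$.

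Now fix a sufficiently large $k$. Then $T_0$ is invertible, and every $T_\theta$ is invertible modulo $M_n(\mc K_\sigma)$. It follows that $\Ind(T_1) = 0$.

Next we put
\[
D_\theta = (1-\theta)D + \theta\Op(f^+), \qquad T'_\theta = P(D_\theta + \Op(f^-))P.
\]
By \eqref{eq:F} and \eqref{eq:compact}, $(T'_\theta)^2 = P + (PD_\theta P)^2$ modulo $M_n(\mc K_\sigma)$. This is invertible, because $(PD_\theta P)^2$ has degree 2. Since $T'_0 = T_1$ and $T'_1 = P\Op(F)P$, we obtain \eqref{eq:zero}.

It remains to return to the Hilbert module. The grading, $\Op(F)$, $\pi(\mc A_\sigma)$ and the finite matrices over $\mc A_0$ act both on $E$ and on $\mc E \rtimes \Gamma$. Let $\mc B'$ be the closed subalgebra of $\mc B_\sigma \oplus \mc B(\mc E \rtimes \Gamma)$ that they generate, and let $\mc K'$ be the closure of the finite matrices in $\mc B'$. This is an ideal. It contains $\Op(F)^2 - 1$ and $[\Op(F),\pi(\mc A_\sigma)]$, because the truncations used above converge in both norms. So $P\Op(F)P$ has an index in $K_0(\mc K')$, which maps to \eqref{eq:zero} and to \eqref{eq:index}. The argument for \eqref{eq:KK} applies to $\mc K'$ as well, and shows that $K_0(\mc K') \to K_0(\mc K_\sigma)$ is an isomorphism. Hence the index in $K_0(\mc K')$ is zero, and so is \eqref{eq:index}.
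\end{proof}

\subsection{Reduction to parabolic subalgebras} \

We deduce from Theorem \ref{thm:vanishing} that, in a suitable sense, the K-theory of $A$ comes from the $A_J$ with $J \neq S$.

For an increasing family of $C^*$-subalgebras $D_L \subset D = D_S$, indexed by $L \subset S$, we define
\[
\mc T(D) = \{ g \in C_0(O,D) : g(y) \in D_{\supp y} \text{ for all } y \in O \},
\]
where $\supp y = \{t : y_t > 0\}$. Put $O^\circ = (0,\infty)^S$, and let $j : C_0(O^\circ) \otimes D \to \mc T(D)$ be the inclusion. It is the inclusion of an ideal, and the quotient involves only the $D_L$ with $L \neq S$. We note that $O^\circ \times O^\circ \cong \C^S$ as $\Gamma$-spaces.

\begin{prop}\label{prop:zero}
If $W$ is infinite, then the map
\[
(1 \otimes j)_* : K_*^\Gamma \big( C_0(O^\circ \times O^\circ) \otimes A \big) \to K_*^\Gamma \big( C_0(O^\circ) \otimes \mc T(A) \big)
\]
is zero.
\end{prop}
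\begin{proof}
It suffices to treat $K_0$, because the statement for $K_0$ and $Z \times S^1$ contains the statement for $K_1$ and $Z$.

Put $\mc X' = \mc X \setminus \{(1,S)\}$. The decomposition $\mc E = (\ell^2(\mc X') \otimes A) \oplus [1,S]A$ is preserved by $\Gamma$ and $\pi(A)$. Since $v(1) = 0$, it is also preserved by $\Op_\lambda(\overline Q)$. Write $\phi = \phi' \oplus \phi''$ accordingly. On $[1,S]A$ the operator $\Op(F)$ is zero, and $\Gamma$ acts on $e_S$ by a sign character. So $\phi''_*(y(p))$ is $(-1)^{|S|}$ times the twist of $[p]$ by that character. Such classes generate $K_0^\Gamma(A)$. By Theorem \ref{thm:vanishing}, $\phi'_*(y(p)) = -\phi''_*(y(p))$. Hence $\phi'_*$ is surjective, and by Bott periodicity so is
\[
(1 \otimes \phi')_* : K_0^\Gamma \big( C_0(O^\circ \times O^\circ) \otimes A \otimes Q \big) \to K_0^\Gamma \big( C_0(O^\circ \times O^\circ) \otimes A \big).
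\]
We will factor the composition of this map with $(1 \otimes j)_*$ through the zero group.

Let $Q_L \subset Q$ consist of the $f$ such that $f_{J',J} = 0$ unless $J \cup J' \subset L$. On the summand of $\mc E$ indexed by $J$, the operator $\pi(a)$ is induced from $A_J$. So for $f \in Q_L$ the operator $\pi(a)\Op_\lambda(f)$ lies in $\mc K(\ell^2(\mc X)) \otimes A_L$. By Lemma \ref{lem:comm}, the formula
\[
\psi_\lambda(a \otimes g)(y) = \pi(a) \Op_\lambda(g(y)) \big|_{\ell^2(\mc X') \otimes A}
\]
defines an equivariant asymptotic morphism from $A \otimes \mc T(Q)$ to $\mc K(\ell^2(\mc X')) \otimes \mc T(A)$. The commutators tend to 0 uniformly in $y$, because $g$ has relatively compact range. On the ideal $A \otimes C_0(O^\circ) \otimes Q$, $\psi$ agrees with $j \circ (1 \otimes \phi')$.

For $x \in O$ and $J \subset S$ put $L(x,J) = \{ t \notin J : x_t = 0 \}$. By \eqref{eq:Q}, $f(x)_{J',J} \neq 0$ implies $L(x,J') = L(x,J)$. So
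\[
\mc J_i = \{ g \in \mc T(Q) : g(y)(x)_{J',J} = 0 \text{ whenever } |L(x,J)| > i \}
\]
is a $\Gamma$-stable ideal, and $\mc J_0 \subset \cdots \subset \mc J_{|S|} = \mc T(Q)$.

For every $(w,J) \in \mc X'$ the set $L(v(w),J)$ is nonempty. Indeed, if $w \neq 1$ it contains every $t$ with $w\alpha_t \in \Phi^-$, and if $w = 1$ it equals $S \setminus J$. Hence $\Op_\lambda(g(y))$ vanishes on $\ell^2(\mc X')$ for $g \in \mc J_0$. So $\psi$ factors through $A \otimes (\mc T(Q)/\mc J_0)$.

The $(J',J)$-entry of an element of $\mc T(Q)$ is an arbitrary $C_0$-function on
\[
\{ (x,y) \in O \times O : x_t > 0 \text{ for } t \in J \triangle J', \ y_t > 0 \text{ for } t \in J \cup J' \}.
\]
Consider the stratum of this set where $L(x,J)$ equals a given $L$. If it is nonempty, then $L$ is disjoint from $J \cup J'$, so the coordinates $y_t$ with $t \in L$ are unconstrained. Restriction to the strata therefore gives
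\[
\mc J_i / \mc J_{i-1} \cong \bigoplus\nolimits_{|L| = i} C_0([0,\infty)^L) \otimes \mc J_0(S \setminus L),
\]
where $\mc J_0(S \setminus L)$ is the analogue of $\mc J_0$ for the index set $S \setminus L$. For $i \geq 1$ this algebra is equivariantly contractible: translate all $y_t$ with $t \in L$ by the same $r \in [0,\infty]$.

These algebras are nuclear, so the filtration can be tensored with $C_0(O^\circ) \otimes A$. The six-term exact sequences give
\[
K_*^\Gamma \big( C_0(O^\circ) \otimes A \otimes (\mc T(Q)/\mc J_0) \big) = 0.
\]
The composition $(1 \otimes j)_* \circ (1 \otimes \phi')_*$ factors through this group.
\end{proof}

\subsection{Independence of the parameters} \
\label{par:main}

We can now carry out the induction on the rank. After that we drop the finiteness assumptions on $S$ and $\Gamma$.

\begin{thm}\label{thm:finite}
In the setting of Paragraph \ref{par:families}, suppose that $Z$ is contractible. For every $z \in Z$, evaluation at $z$ induces an isomorphism
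\[
K_*(A(Z) \rtimes \Gamma) \to K_*(C_r^*(W,q_z) \rtimes \Gamma).
\]
\end{thm}
\begin{proof}
Let $I$ be the kernel of evaluation at $z$, and put $I_L = I \cap A_L$. We prove that $K_*^\Gamma(I) = 0$ by induction on $|S|$, for all $\Gamma$ simultaneously.

Suppose first that $W$ is finite. All fibres of $A \rtimes \Gamma$ over $Z$ have dimension $|W| \, |\Gamma|$. A system of matrix units in one fibre lifts to a system of matrix units over a neighbourhood, since finite dimensional $C^*$-algebras are semiprojective. The lifts stay linearly independent nearby, so they form a basis of the nearby fibres. Thus $A \rtimes \Gamma$ is the section algebra of a locally trivial bundle of $C^*$-algebras. As $Z$ is contractible, that bundle is trivial, and evaluation at $z$ is a homotopy equivalence.

Now let $W$ be infinite, and consider
\begin{equation}\label{eq:jI}
(1 \otimes j)_* : K_*^\Gamma \big( C_0(O^\circ \times O^\circ) \otimes I \big) \to K_*^\Gamma \big( C_0(O^\circ) \otimes \mc T(I) \big).
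\end{equation}
Let $Z \vee Z$ be two copies of $Z$, glued at $z$. Restriction to the second copy gives an extension
\[
0 \to I \to A(Z \vee Z) \to A(Z) \to 0.
\]
The folding map $Z \vee Z \to Z$ splits it, compatibly with $\Gamma$ and with the parabolic subalgebras. So the target of \eqref{eq:jI} embeds in the corresponding group for $A(Z \vee Z)$. By Proposition \ref{prop:zero}, \eqref{eq:jI} is the zero map.

On the other hand, the quotient of $C_0(O^\circ) \otimes \mc T(I)$ by $C_0(O^\circ \times O^\circ) \otimes I$ has a $\Gamma$-stable filtration with subquotients
\[
\bigoplus\nolimits_{|L| = i} C_0(O^\circ \times (0,\infty)^L) \otimes I_L, \qquad 0 \leq i < |S|.
\]
The $\Gamma$-equivariant K-theory of such a subquotient is a direct sum of groups $K_*^{\Gamma_L}(C_0(Y) \otimes I_L)$. Here $\Gamma_L$ is the stabilizer of $L$, and $Y$ is a real representation of $\Gamma_L$. The space $Y$ is filtered by finitely many equivariant cells $\Gamma_L/\Gamma' \times \R^m$. Such a cell contributes $K_{*+m}^{\Gamma'}(I_L)$, which is zero by the induction hypothesis. Hence \eqref{eq:jI} is an isomorphism.

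It follows that the domain of \eqref{eq:jI} is zero. By Bott periodicity $K_*^\Gamma(I) = 0$.
\end{proof}

The definition of $A(Z)$ also makes sense for infinite $S$, when each $q_z(s)$ is continuous in $z$.

\begin{thm}\label{thm:main}
Let $(W,S)$ be a Coxeter system with $S$ countable. Let $\Omega$ be a countable group that acts on $(W,S)$ and satisfies the Baum--Connes conjecture with coefficients. Let $\natural : \Omega^2 \to U(1)$ be a $2$-cocycle.
\begin{enumerate}[\textup{(}a\textup{)}]
\item Let $(q_z)_{z \in Z}$ be a continuous family of $\Omega$-invariant positive parameter functions, with $Z$ compact, metrizable and contractible. For every $z \in Z$, evaluation at $z$ induces an isomorphism
\[
K_*(A(Z) \rtimes_{r,\natural} \Omega) \to K_*(C_r^*(W,q_z) \rtimes_{r,\natural} \Omega).
\]
\item For every $\Omega$-invariant positive parameter function $q$ there is a canonical isomorphism
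\[
K_*(C_r^*(W) \rtimes_{r,\natural} \Omega) \to K_*(C_r^*(W,q) \rtimes_{r,\natural} \Omega).
\]
\end{enumerate}
\end{thm}
\begin{proof}
(a) First let $\Omega$ be finite and $\natural$ trivial. The algebra $A(Z)$ is the inductive limit of the $A_J$, with $J \subset S$ finite and $\Omega$-stable, and likewise for $C_r^*(W,q_z)$. So the claim follows from Theorem \ref{thm:finite} and the continuity of K-theory.

Next let $\Omega$ be finite and $\natural$ arbitrary. We may assume that the values of $\natural$ are roots of unity. As in \cite{Sol}, the twisted crossed product is then a natural direct summand of the crossed product with a finite central extension of $\Omega$. This reduces the claim to the previous case.

In general, there is an action of $\Omega$ on the compact operators $\mc K$ such that $D \rtimes_{r,\natural} \Omega'$ is Morita equivalent to $(D \otimes \mc K) \rtimes_r \Omega'$. This holds naturally in $D$, for every subgroup $\Omega' \subset \Omega$ \cite{PaRa}. Now we use the going-down principle \cite{CEO,MeNe}. It says that if $\Omega$ satisfies the Baum--Connes conjecture with coefficients, and an equivariant homomorphism of separable $C^*$-algebras induces isomorphisms on $K_*^\Gamma$ for all finite $\Gamma \subset \Omega$, then it induces an isomorphism on the K-theory of the reduced crossed products with $\Omega$.

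(b) Apply part (a) to a path from $1$ to $q$, for instance $\epsilon \mapsto q^\epsilon$ with $\epsilon \in [0,1]$. The space of invariant parameter functions is convex in the coordinates $\log q(s)$. So any two paths bound a disc, and part (a) for that disc shows that they give the same isomorphism.
\end{proof}

By \cite{HiKa} the hypothesis on $\Omega$ holds for all groups with the Haagerup property, in particular for all amenable groups.

\section{Examples}

\subsection{Reflection groups and buildings} \

Coxeter groups have the Haagerup property \cite{BJS}, so they satisfy the Baum--Connes conjecture \cite{HiKa}. For finite $S$, the Davis complex is a model for the classifying space for proper actions $\underline EW$. Theorem \ref{thm:main} therefore gives:

\begin{cor}\label{cor:BC}
For every Coxeter system of finite rank and every positive parameter function $q$, there is a canonical isomorphism
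\[
K_*^W(\underline EW) \to K_*(C_r^*(W,q)).
\]
\end{cor}

The left hand side has been computed for even Coxeter groups \cite{San} and for cocompact reflection groups of hyperbolic 3-space \cite{LORS}. These computations now apply to all $q$. For instance, by \cite{LORS} the groups $K_*(C_r^*(W,q))$ are torsion-free in the latter case.

Let $G$ be a locally compact group with a continuous, proper, type-preserving and strongly transitive action on a locally finite building of type $(W,S)$. Complete Kac--Moody groups over finite fields provide examples. Let $B$ be the stabilizer of a chamber and $e_B \in C_r^*(G)$ the associated projection. Then $C_c(B \backslash G / B) \cong \mc H(W,q)$, where $q(s)+1$ is the number of chambers in a panel of type $s$. The Plancherel trace is faithful on $e_B C_r^*(G) e_B$, so this corner is $C_r^*(W,q)$. Corollary \ref{cor:BC} gives
\[
K_*(e_B C_r^*(G) e_B) \cong K_*^W(\underline EW).
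\]

\subsection{Type $\tilde A_2$} \

We show that Theorem \ref{thm:main} is specific to the reduced completion. Let $C^*(W,q)$ be the universal $C^*$-completion of $\mc H(W,q)$. The following is the usual spectral gap argument for property (T), compare \cite{DyJa}.

\begin{prop}\label{prop:max}
Let $W$ be of type $\tilde A_2$ and let $q > 1$. The map $K_0(C^*(W,q)) \to K_0(C_r^*(W,q))$ is not injective. Consequently Theorem \ref{thm:main}.a fails for the universal completions along the path $\epsilon \mapsto q^\epsilon$, with $\Omega$ trivial.
\end{prop}
\begin{proof}
For $s \in S$ consider the projection $p_s = (q^{1/2} - N_s)/(q^{1/2} + q^{-1/2})$. Put $\Delta = \sum_s p_s$ and $c = q^{1/2}/(q+1) < 1/2$. For $s \neq t$, the element $p_s + p_t$ lies in a Hecke algebra of type $A_2$. It acts as 0 and 2 in the two characters of that algebra, and with eigenvalues $1 \pm c$ in the two-dimensional irreducible representation. So $(p_s + p_t)^2 \geq (1-c)(p_s + p_t)$. Summing over the three pairs gives $\Delta^2 \geq (1-2c)\Delta$.

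Hence the spectral projection $p$ of $\Delta$ at 0 lies in $C^*(W,q)$. The character $N_s \mapsto q^{1/2}$ sends $p$ to 1, so $[p] \neq 0$. A vector in $\ell^2(W)$ killed by $\Delta$ is killed by every $p_s$. By \eqref{eq:mult} its coefficients are proportional to $q^{\ell(w)/2}$, so it is zero. Thus $p$ maps to 0 in $C_r^*(W,q)$.

The two completions agree at $q=1$, because $W$ is amenable. Suppose that both evaluation maps for the universal completion of the family were isomorphisms on K-theory. Comparison with Theorem \ref{thm:main}.a would then show that $K_0(C^*(W,q)) \to K_0(C_r^*(W,q))$ is bijective, a contradiction.
\end{proof}

\end{document}
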